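# Edge universality for Bergman kernels in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a Hermitian metric is not positively curved, or when sections must vanish to high order along a submanifold, the Bergman kernels of $L^k$ concentrate on a droplet determined by a free boundary problem. We find their scaling limit at every point where the droplet has positive upper density and the curvature is positive, off the augmented base locus. We assume no symmetry and no regularity of the droplet. The possible limits are indexed exactly by the convex cones with interior in $\mathbb R^n$. Outside a set of real codimension two, the limit at such a boundary point is the error-function kernel. The main step is an analogue of Caffarelli's free boundary theorem for plurisubharmonic envelopes.

## 1. Introduction

For a positive real-analytic metric, Rouby, Sjöstrand and Vũ Ngọc [RSV] describe the Bergman kernel of $L^k$ up to exponentially small errors. Their introduction points to the program of understanding *partial* Bergman kernels. For these, and for metrics that are not positive, the usual expansion holds inside a droplet and the kernel is exponentially small outside it. This paper concerns the transition between the two regimes.

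### 1.1 Setting

Let $X$ be a projective manifold of dimension $n$ and $L$ a holomorphic line bundle. We write metrics additively, so that the squared norm of a section is $|s|^2e^{-\phi}$. We abbreviate plurisubharmonic to psh. The data are as follows.

* An effective divisor $D=\sum t_iD_i$, possibly zero, with prime components $D_i=\{\sigma_i=0\}$. Put $\phi_D=\sum t_i\log|\sigma_i|^2$. We assume either that $D$ is rational and $L-D$ is big, or that $D$ is real and $L-D$ is ample.
* A metric $\phi=\phi_0+q$ on $L$. Here $\phi_0$ is smooth, and $q:X\to(-\infty,+\infty]$ is continuous, not identically infinite, and smooth where finite. Put $X_1=\{q<\infty\}\setminus\operatorname{supp}D$.
* A measure $\mu$ on $X_1$ with positive continuous density, such that $e^{-k_0q}\mu$ has bounded density for some $k_0$.

For $k\ge k_0$ let
$$V_k=\{s\in H^0(X,L^k):\operatorname{ord}_{D_i}s\ge kt_i\},\qquad \|s\|^2=\int|s|^2e^{-k\phi}d\mu .$$
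Let $K_k$ be the reproducing kernel of $V_k$. Put $\mathcal K_k(x,y)=K_k(x,y)e^{-k(\phi(x)+\phi(y))/2}$ and $\rho_k(x)=\mathcal K_k(x,x)$.

This setting includes:

* arbitrary smooth metrics on big line bundles;
* partial Bergman kernels of sections vanishing to order $tk$ along a submanifold, after blowing it up;
* polynomials of degree $\le k$ on $\mathbb C^n$ with weight $e^{-kQ}$, where $\liminf_{z\to\infty}Q/\log|z|^2>1$.

Define
$$\check\phi=\sup\{\psi\le\phi:\ \psi-\phi_D\text{ is psh}\},\qquad u=\phi-\check\phi,\qquad S=\{x\in X_1:u(x)=0\}.$$
The set $S$ is the *droplet*. We work in the open set
$$\Omega=\{x\in X_1\setminus\mathbb B_+(L-D):\ dd^c\phi(x)>0\},$$
where $\mathbb B_+$ is the augmented base locus.

### 1.2 Previous results

Berman [B1] proved that $\check\phi$ is $C^{1,1}$ off $\mathbb B_+$, found the limit of $k^{-n}\rho_k$ almost everywhere, and obtained the full expansion in the interior of $S\cap\Omega$. He left the behaviour at $\partial S$ as an open problem [B2].

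For $n=1$, Hedenmalm and Wennman [HW] proved that the error-function kernel appears at the edge, for real-analytic weights with regular droplets. Cronvall and Wennman [CW] gave a direct proof that allows several components.

For $n\ge2$ the edge limit was known under symmetry or product assumptions:

* Ross and Singer [RS] and Zelditch and Zhou [ZZ1] assume a holomorphic circle action.
* Molag treats a family of quadratic weights [M1], and radial weights and sums of planar weights [M2]. In [M2] he conjectures the error-function limit for all $C^2$ strictly psh weights on $\mathbb C^n$ whose droplet has smooth boundary.

A related theorem [ZZ2] concerns spectral subspaces of Toeplitz operators, where the interface is prescribed rather than free.

As for the free boundary itself, the case $n=1$ is the classical obstacle problem, treated by Caffarelli [C]. For $n\ge2$ the equation outside $S$ is the degenerate equation $(dd^c\check\phi)^n=0$. The only regularity result I know of without symmetry is perturbative, for small vanishing orders [RW].

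### 1.3 New results

A point of $S\cap\Omega$ is *thin* if $S$ has Lebesgue density zero there, and *thick* otherwise. Let $T$ be the set of thin points. Holomorphic coordinates are *normalized at $x_0$* if $\phi_{j\bar l}(x_0)=\delta_{jl}$.

A *model set* is a unitary image of $\Gamma+i\mathbb R^n$, where $\Gamma\subset\mathbb R^n$ is closed and convex with nonempty interior. A *model cone* is a model set that is a cone with vertex $0$.

We write $S_j\to Z$ if each compact subset of $\operatorname{int}Z$ eventually lies in $S_j$, and each compact set disjoint from $Z$ eventually misses $S_j$. For closed convex $Z$ this implies local convergence in measure.

**Theorem A (the free boundary).** *Let $x_0$ be thick, and use coordinates normalized at $x_0$.*

1. *There is a model cone $Z$ such that, as $r\to0$,*
$$(S-x_0)/r\to Z,\qquad r^{-2}u(x_0+rz)\to2\operatorname{dist}(z,Z)^2\ \text{ locally uniformly.}$$
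2. *If $x_j\in S$, $x_j\to x_0$ and $r_j\to0$, then along a subsequence the same limits hold for $(S-x_j)/r_j$ and $r_j^{-2}u(x_j+r_jz)$, with a model set $Z'\supset Z$ in place of $Z$.*
3. *If $x_0\in\partial S$, then $Z\ne\mathbb C^n$, and near $x_0$ the set $S$ is the epigraph of a Lipschitz function. In particular $T$ is closed in $\Omega$.*

*Call a thick boundary point* regular *if $Z$ is a half-space, and a* corner *otherwise.*

4. *The corners are covered by countably many Lipschitz graphs of real dimension $2n-2$.*
5. *Every model cone occurs, already for smooth metrics on $\mathcal O(1)\to\mathbb P^n$.*

Write $z\cdot w=\sum z_jw_j$ and $z^2=z\cdot z$, and define
$$K_\Gamma(z,w)=\frac{e^{z\cdot\bar w}}{\pi^n}\Big(\frac2\pi\Big)^{n/2}\int_\Gamma e^{-2\left(t-\frac{z+\bar w}2\right)^2}dt .$$

**Theorem B (all scaling limits at thick points).** *Let $x_0$ be thick, and let $\mu'$ be the density of $\mu$ at $x_0$ in normalized coordinates. Suppose that $x_k\in S$, $x_k\to x_0$ and $\sqrt k(S-x_k)\to\Gamma+i\mathbb R^n$ along a sequence of $k$, the limit being a model set. Then there are unimodular functions $c_k$ such that, locally uniformly on $\mathbb C^n\times\mathbb C^n$,*
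$$\frac{\mu'}{k^n}\,c_k(z)\overline{c_k(w)}\;\mathcal K_k\Big(x_k+\frac z{\sqrt k},\,x_k+\frac w{\sqrt k}\Big)\longrightarrow K_\Gamma(z,w)\,e^{-(|z|^2+|w|^2)/2}.$$

*After a unitary change of coordinates, this applies to the full sequence with $x_k=x_0$. If $x_0$ is regular, it applies to every sequence $x_k\in\partial S$ tending to $x_0$, and then*
$$K_\Gamma(z,w)=\frac{e^{z\cdot\bar w}}{2\pi^n}\operatorname{erfc}\Big(\frac{z_1+\bar w_1}{\sqrt2}\Big).\tag{1}$$

*Let $d$ and $dV$ be the distance and volume of the Kähler metric $(\phi_{j\bar l})$ on $\Omega$, Euclidean when $\phi=|z|^2$. Then, uniformly on compact subsets of $\Omega\setminus T$,*
$$\frac{\pi^n}{k^n}\,\rho_k(x)\frac{d\mu}{dV}(x)=\Big(\frac{2k}\pi\Big)^n\int_{S\cap\Omega}e^{-2k\,d(x,y)^2}dV(y)+o(1).\tag{2}$$

**Theorem C (two consequences).**

1. *Let $\phi$ be smooth and semipositive on $X$, and positive off a prime divisor $E$. Let $D=tE$, and suppose $L-tE$ is ample for $0<t<t_*$. Then for almost every such $t$, the limit (1) holds at $\mathcal H^{2n-1}$-almost every boundary point of the droplet.*
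2. *Let $D$ be rational and let $q$ be only $C^2$ where finite. If $x_0\in S\cap\Omega$ and $(S-x_0)/r$ converges locally in measure to a half-space, then (1) holds with $x_k=x_0$.*

Part 1 removes the circle action from the leading-order theorem of Ross and Singer. Part 2 proves Molag's conjectures, with lengths and normals measured in normalized coordinates. His polynomials have degree $<k$, which amounts to absorbing $e^{-Q}$ into $\mu$.

We claim no rate of convergence, and we make no assertion at thin points. For $n=1$ the thin points are the singular points of the classical obstacle problem.

**Ideas and credits.** Section 3 follows the outline of Caffarelli's convexity argument and uses the translation trick of Bedford and Taylor [BT]. In place of the Harnack inequality, which is unavailable here, it uses a barrier built with Hörmander's theorem.

Section 4 works on the graph of $\partial\check\phi$, the analogue of the manifold $\Lambda_\Phi$ in [RSV]. We show that it is a local maximum set in the sense of Słodkowski [Sl], using the plurisubharmonicity of saddle values from Sjöstrand's calculus [Sj]. The square root in Proposition 6 is suggested by [NN].

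Section 6 extends to higher dimension the strategy of [CW]: a Paley–Wiener upper bound and a peak-section lower bound.

## 2. Standard tools

**Regularity.** Fix a smooth metric $\phi_1$ on $L-D$, and put $q_1=\phi-\phi_D-\phi_1$. This function is continuous, and finite exactly on $X_1$. Fix a closed ball $B\subset X_1$. By the usual compactness of psh metrics, there is $a\ge\max_Bq_1$ with the following property: a psh metric $\psi'$ on $L-D$ with $\psi'-\phi_1\le q_1$ on $B$ satisfies $\psi'-\phi_1\le a$ on $X$.

So the constraint $\psi\le\phi$ need only be checked on the compact set $X_2=\{q_1\le a+1\}\subset X_1$. We may also truncate $q_1$ smoothly above the level $a+1$ without changing the envelope.

Envelopes of $C^2$ metrics on big line bundles are locally $C^{1,1}$ off $\mathbb B_+$ [B1, Theorem 1.1]. Envelopes of smooth obstacles in Kähler classes are $C^{1,1}$ [To, CZ]. Hence $\check\phi$ is locally $C^{1,1}$ in $\Omega$. Moreover $\check\phi-\phi_D$ is psh, and $\check\phi$ is maximal on $\Omega\setminus S$, that is, $(dd^c\check\phi)^n=0$ there.

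Maximality is preserved by locally uniform limits. It gives the following principle [BT].

**Comparison.** Let $\psi$ be continuous and psh near a closed ball $B$, and maximal off a closed set $S$. If $v$ is psh near $B$ and $v\le\psi$ on $\partial B\cup(S\cap B)$, then $v\le\psi$ on $B$.

**Upper bound.** Let $s\in V_k$ with $\|s\|=1$. The submean inequality on balls of radius $k^{-1/2}$ gives $|s|^2e^{-k\phi}\le Ck^n$ on $X_2$. Thus $k^{-1}\log(|s|^2/Ck^n)$ competes in the definition of $\check\phi$, and
$$\rho_k\le Ck^ne^{-ku}\quad\text{on }X_1.\tag{3}$$

**Hörmander's theorem** [De, Théorème 5.1]. Let $\Psi$ be a psh metric on a line bundle over a projective manifold or a ball. Let $\alpha$ be a smooth $\bar\partial$-closed $(n,1)$-form with values in this bundle. Suppose $\alpha$ has compact support in a coordinate patch on which $dd^c\Psi\ge c\,dd^c|z|^2$, with $c>0$. Then $\bar\partial v=\alpha$ has a solution with
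$$\int|v|^2e^{-\Psi}\le C_nc^{-1}\int|\alpha|^2e^{-\Psi}d\lambda,$$
provided the right side is finite. Here $\lambda$ is Lebesgue measure.

**Blow-ups.** Fix $x_0\in S\cap\Omega$ and a small normalized chart in which
$$dd^c\phi\ge\tfrac12dd^c|z|^2,\qquad |D^2u|\le M,\qquad|D^2\check\phi|\le M.$$
Let
$$P_x(h)=\phi(x)+2\sum\phi_j(x)h_j+\sum\phi_{jl}(x)h_jh_l.$$
As $x\to x_0$ and $r\to0$, locally uniformly in $z$,
$$r^{-2}\big(\phi(x+rz)-\operatorname{Re}P_x(rz)\big)\to|z|^2.\tag{4}$$

Since $u$ and $\nabla u$ vanish on $S$, the functions $u_{x,r}(z)=r^{-2}u(x+rz)$ with $x\in S$ form a precompact family. A *blow-up* is a locally uniform limit $U=\lim u_{x_j,r_j}$ with $x_j\in S$, $x_j\to x_0$ and $r_j\to0$. It satisfies $U\ge0$, $U(0)=0$ and $|D^2U|\le M$. By (4), $|z|^2-U$ is psh on $\mathbb C^n$ and maximal on $\{U>0\}$.

Finally, $D^2u=0$ almost everywhere on $S$, so $dd^c\check\phi=dd^c\phi$ almost everywhere on $S$.

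## 3. Convexity and uniqueness of tangent cones

**Lemma 1.** *If $u\le\varrho^2/2$ on the boundary of a ball $B(y,\varrho)$ in the chart, then $y\in S$.*

*Proof.* The function $\phi-\frac12|z-y|^2$ is psh, and is at most $\check\phi$ on $S$ and on the sphere. Comparison gives $\phi(y)\le\check\phi(y)$. ∎

Consequently,
$$u_{x_j,r_j}\to U\quad\text{implies}\quad(S-x_j)/r_j\to\{U=0\}.\tag{5}$$

The next lemma is the key estimate. Write $B_N=B(0,N)$.

**Lemma 2.** *Let $N\ge20$. Let $\psi$ be psh on $B_N$ with $|D^2\psi|\le M$, and maximal off a relatively closed set $S$. Assume that $|S\cap B_1|\ge\delta$, and that $dd^c\psi\ge\frac12dd^c|z|^2$ almost everywhere on $S$. Let $v$ be psh on $B_N$, with $v\le\psi$ on $S$ and $v\le\psi+\eta$ on $B_N$, where $\eta\ge0$. Then*
$$v\le\psi+\frac{A\eta}{\log N}\quad\text{on }B_1,\qquad A=A(n,M,\delta).$$

*Proof.* All constants depend only on $n,M,\delta$. Fix $a\in B_1$. Subtracting an affine function from $\psi$ and $v$, assume that $\psi$ and $\nabla\psi$ vanish at $a$.

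Convolve $\psi$ with a radial smooth probability density supported in $B_4$ and positive on $\overline B_3$. The result $\tilde\psi$ is psh, and $|\tilde\psi-\psi|\le8M$ on $B_{N-4}$. By the assumptions on $S$, we have $dd^c\tilde\psi\ge c\delta\,dd^c|z|^2$ on $B_2$.

Choose $\chi\in C_c^\infty(B(a,1))$ with $0\le\chi\le1$ and $\chi=1$ on $B(a,\frac12)$. For a large constant $m$, the weight
$$\Psi=m\tilde\psi+n\chi\log|z-a|^2$$
is psh on $B_{N-4}$, and $dd^c\Psi\ge dd^c|z|^2$ on $B(a,1)$. Solve $\bar\partial g=\bar\partial\chi$ with $\int|g|^2e^{-\Psi}\le C$. The singularity of $\Psi$ forces $g(a)=0$. Thus $f=\chi-g$ is holomorphic, and
$$f(a)=1,\qquad\int_{B_{N-4}}|f|^2e^{-m\psi}\le C .$$

On each unit ball, $\psi$ is within $M/2$ of an affine function. The submean inequality therefore gives
$$|f(z)|^2e^{-m\psi(z)}\le C\int_{B(z,1)}|f|^2e^{-m\psi},\qquad|z|\le N-5 .$$
The shells $\{R-1<|z|<R+1\}$ with $R$ even and $2\le R\le N-5$ are disjoint, and there are at least $N/4$ of them. So for one such $R$ and a constant $C_1>1$,
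$$|f|^2e^{-m\psi}\le C_1\ \text{ on }\overline B_R,\qquad|f|^2e^{-m\psi}\le C_1/N\ \text{ on }\partial B_R .$$

Put $b=m^{-1}\log(|f|^2/C_1)$ and $\varepsilon=m\eta/\log N$. The psh function $(v+\varepsilon b)/(1+\varepsilon)$ is at most $\psi$ on $S\cap B_R$ and on $\partial B_R$. By comparison it is at most $\psi(a)=0$ at $a$. This says $v(a)\le\eta\log C_1/\log N$. ∎

Let $\gamma(x,r)$ be the least $\gamma\ge0$ for which $u+\frac\gamma2|z|^2$ is convex on $B(x,r)$. Thus $\gamma\le M$. Let $\varpi$ be the modulus of continuity of $D^2\phi$ in the chart.

**Lemma 3.** *If $|S\cap B(x,r)|\ge\delta r^{2n}$, $N\ge20$, and $B(x,2Nr)$ lies in the chart, then*
$$\gamma(x,r)\le\frac A{\log N}\,\gamma(x,2Nr)+\varpi(2Nr).\tag{6}$$

*Proof.* Let $|h|<Nr$, and write $\Delta_hf=f(\cdot+h)+f(\cdot-h)-2f$. Put $c_h=\sup_{B(x,Nr)}\Delta_h\phi$. The function
$$v=\tfrac12\big(\check\phi(\cdot+h)+\check\phi(\cdot-h)-c_h\big)$$
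is psh on $B(x,Nr)$. On this ball,
$$-\Delta_hu-\varpi(2Nr)|h|^2\le2(v-\check\phi)\le-\Delta_hu .$$
The right side is nonpositive on $S$, and is at most $\gamma(x,2Nr)|h|^2$ everywhere. Lemma 2, rescaled by $r$, gives
$$2(v-\check\phi)\le\frac A{\log N}\gamma(x,2Nr)|h|^2\quad\text{on }B(x,r).$$
Combined with the left inequality, this proves (6). ∎

Taking $N=r^{-1/2}$ in (6), we obtain, for each fixed $\delta>0$,
$$\gamma(x,r)\to0\ \text{ as }r\to0,\ \text{ uniformly over }x\text{ near }x_0\text{ with }|S\cap B(x,r)|\ge\delta r^{2n}.\tag{7}$$

**Lemma 4 (persistence).** *Suppose $x_0+r_jB(p,\varrho)\subset S$ for some sequence $r_j\to0$, and let $0<\varrho'<\varrho$. Then there is $r_*>0$ such that*
$$x+rB(p,\varrho')\subset S\qquad\text{for all }x\in S\cap B(x_0,r_*)\text{ and }0<r<r_* .$$

*Proof.* After scaling, $B(p,\varrho)\subset B_1$. Use Lemma 3 with $\delta=|B(p,\varrho')|$, and fix $N\ge20$ with $A/\log N\le\frac12$. Since $\phi$ is smooth, $\varpi(s)\le C_0s$. Put
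$$\varepsilon_i=(3/4)^i\varepsilon,\qquad\varrho_0=\tfrac12(\varrho+\varrho'),\qquad\varrho_{i+1}=\varrho_i-2N\sqrt{\varepsilon_i},$$
where $\varepsilon>0$ is so small that $\varrho_i>\varrho'$ for all $i$.

Take $s_0=r_j$ very small, and set $s_i=(2N)^{-i}s_0$. Let $x\in S$ with $|x-x_0|<(\varrho-\varrho_0)s_0$. We prove by induction that
$$x+s_iB(p,\varrho_i)\subset S,\qquad\gamma(x,s_i)\le\varepsilon_i .$$
For $i=0$ the inclusion is clear. The bound follows from (7) if $s_0$ is small enough. We may also assume $C_0s_0\le\varepsilon/4$.

Assume the claim for $i$. The function $u$ vanishes at $x$ and on $x+s_iB(p,\varrho_i)$. So $u\le\varepsilon_is_i^2/8$ on the segments joining them, and hence on $x+rB(p,\varrho_i)$ for every $r\le s_i$. Lemma 1, with radius $s_i\sqrt{\varepsilon_i}$, now gives
$$x+rB(p,\varrho_{i+1})\subset S\qquad\text{for }s_{i+1}\le r\le s_i.\tag{8}$$
Hence (6) applies at radius $s_{i+1}$, and
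$$\gamma(x,s_{i+1})\le\tfrac12\varepsilon_i+C_0s_i\le\varepsilon_{i+1}.$$
This completes the induction. The inclusions (8) prove the lemma. ∎

## 4. Classification of blow-ups

For $\psi\in C^{1,1}$, write $\partial\psi=(\partial\psi/\partial z_j)_j$ and $p(z)=(z,\partial\psi(z))\in\mathbb C^{2n}$.

**Lemma 5.** *Let $\psi$ be $C^{1,1}$, psh and maximal near $a$. Let $H$ be smooth and strictly psh near $p(a)$. Then $H\circ p$ does not have a local maximum at $a$.*

*Proof.* Suppose it does. The holomorphic part of the Taylor expansion of $H$ gives a polynomial $F$ of degree at most two such that
$$F(p(a))=0,\qquad\operatorname{Re}F(p(z))\le-c|z-a|^2\tag{9}$$
on a small closed ball $B$ centred at $a$, with $c>0$. Write
$$F(z,\zeta)=F_0(z)+V(z)\cdot\zeta+\sum_j(e_j\cdot\zeta)^2,$$
with $F_0,V$ holomorphic and $e_j\in\mathbb C^n$.

Call a continuous function $f$ *admissible* if there are psh functions $\psi_s$ near $B$ with $\psi_s=\psi+sf+O(s^2)$ uniformly on $B$ as $s\downarrow0$. By comparison, an admissible $f$ satisfies $f(a)\le\max_{\partial B}f$. Sums of admissible functions are admissible, by averaging the two families at parameter $2s$. So it suffices to show that each term of $\operatorname{Re}F\circ p$ is admissible, for this contradicts (9).

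For the first two terms use $\psi+s\operatorname{Re}F_0$ and $\psi(z+\frac s2V(z))$.

For $\operatorname{Re}(e\cdot\partial\psi)^2$, let $\psi^s$ be a radial mollification of $\psi$ at scale $s$. Its Hessian is uniformly bounded, $\psi^s=\psi+O(s^2)$, and $\partial\psi^s=\partial\psi+O(s)$. Consider the psh function
$$G(z,\tau)=\psi^s(z+\tau e)-s^{-1}\operatorname{Re}\tau^2,\qquad\tau\in\mathbb C\text{ small}.$$
The equation $G_\tau=0$ reads $\tau=s\,e\cdot\partial\psi^s(z+\tau e)$. By contraction it has a smooth solution $\tau(z)=s\,e\cdot\partial\psi(z)+O(s^2)$. The critical value is
$$\psi_s(z):=G(z,\tau(z))=\psi+s\operatorname{Re}(e\cdot\partial\psi)^2+O(s^2).$$

It remains to check that $\psi_s$ is psh. For small $s$ we have $|G_{\tau\tau}|>G_{\tau\bar\tau}\ge0$. Restrict $z$ to a complex line and fix a point on it. A substitution $\tau\mapsto\tau-cz$ arranges $\tau_z=0$ at that point, and preserves both this inequality and the plurisubharmonicity of $G$. Differentiating $G_\tau=0$ gives, at that point,
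$$G_{\tau z}+G_{\tau\bar\tau}\overline{\tau_{\bar z}}=0,\qquad G_{\tau\bar z}+G_{\tau\tau}\tau_{\bar z}=0 .$$
Since $|G_{\tau\bar z}|^2\le G_{\tau\bar\tau}G_{z\bar z}$, we conclude that
$$(\psi_s)_{z\bar z}=G_{z\bar z}+G_{z\tau}\tau_{\bar z}=G_{z\bar z}-G_{\tau\bar\tau}\frac{|G_{\tau\bar z}|^2}{|G_{\tau\tau}|^2}\ge G_{z\bar z}\Big(1-\frac{G_{\tau\bar\tau}^2}{|G_{\tau\tau}|^2}\Big)\ge0 .\qquad∎$$

**Proposition 6.** *Let $U$ be a convex blow-up whose zero set $Z$ contains a nonempty open cone $C$ with vertex $0$. Then $Z$ is a model set and $U=2\operatorname{dist}(\cdot,Z)^2$.*

*Proof.* Put $\psi=|z|^2-U$, and let $\Lambda=p(\mathbb C^n)$ be the graph of $\partial\psi$. Write $\langle a,z\rangle=\operatorname{Re}(\bar a\cdot z)$, and let $D_a$ be the real directional derivative. The complex linear form $\ell_a(z,\zeta)=\frac12(\bar a\cdot z+a\cdot\zeta)$ satisfies
$$\ell_a(p(z))=\langle a,z\rangle-\tfrac14D_aU(z)+\tfrac i4D_{ia}U(z).\tag{10}$$

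*Step 1: a barrier on $\Lambda$.* For $e\in C$, the convex function $U$ vanishes on the ray $\mathbb R_+e$. Hence $D_eU\le0$ everywhere, and (10) gives $\operatorname{Im}\ell_{ie}\ge0$ on $\Lambda$.

Choose a real basis $e_1,\dots,e_{2n}$ of $\mathbb C^n$ inside $C$. The forms $\ell_{ie_j}$ restrict to a basis of the real linear forms on $\{\zeta=\bar z\}$. So they are complex coordinates on $\mathbb C^{2n}$. On $\Lambda$ we have $\operatorname{Re}(1-i\ell_{ie_j})\ge1$. Therefore
$$\beta=\sum_j\operatorname{Re}\,(1-i\ell_{ie_j})^{3/4}$$
is pluriharmonic near $\Lambda$, and $\beta(p)\ge c(1+|p|)^{3/4}$ on $\Lambda$.

*Step 2: a Phragmén–Lindelöf argument.* Let $\{\langle\nu,\cdot\rangle\le b\}$, with $|\nu|=1$, be any half-space containing $Z$. Put $h=\operatorname{Re}\sqrt{\ell_\nu-b}$, using the principal branch. This function is continuous and nonnegative. It vanishes exactly where $\ell_\nu\in(-\infty,b]$, and is pluriharmonic elsewhere. By (10), $h=0$ on $p(Z)$.

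Suppose $h>0$ somewhere on $\Lambda$. Choose $c'>0$ with $c'\log(1+|p|^2)\le\beta/2$ on $\Lambda$, and put
$$H=h-\varepsilon\beta+\varepsilon c'\log(1+|p|^2).$$
For small $\varepsilon>0$, $H$ is positive somewhere on $\Lambda$. Since $h=O(1+|p|^{1/2})$, it tends to $-\infty$ at infinity on $\Lambda$. So it has a positive maximum at some $p(a)$. There $h>0$, so $a\notin Z$ and $H$ is smooth and strictly psh near $p(a)$. This contradicts Lemma 5.

Thus $h=0$ on $\Lambda$. By (10), everywhere on $\mathbb C^n$,
$$D_{i\nu}U=0,\qquad D_\nu U\ge4(\langle\nu,z\rangle-b).\tag{11}$$

*Step 3: the shape of $Z$.* The first identity in (11) shows that $Z$ contains the line $\mathbb R\,i\nu$. Hence $\langle\nu',i\nu\rangle=0$ for any two such normals $\nu,\nu'$. The Hermitian product is therefore real on their real span, and a unitary map carries this span into $\mathbb R^n$. Since $Z$ is closed and convex, it is the intersection of these half-spaces. So in the new coordinates $Z=\Gamma+i\mathbb R^n$.

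*Step 4: the formula for $U$.* Integrating the inequality in (11) in the direction $\nu$ gives $U\ge2(\langle\nu,z\rangle-b)_+^2$. Taking the supremum over half-spaces gives $U\ge2\operatorname{dist}(\cdot,Z)^2$.

Since $U$ is convex and vanishes on $i\mathbb R^n$, it depends only on $\xi=\operatorname{Re}z$. The function $2|\xi|^2-U(\xi)=\psi+\operatorname{Re}z^2$ is psh, hence convex. It lies above its tangent plane at each $t\in\Gamma$, where $U$ and $\nabla U$ vanish. This says $U(\xi)\le2|\xi-t|^2$, which is the reverse inequality. ∎

## 5. Proof of Theorem A

**Parts 1 and 2.** Since $x_0$ is thick, there are $\delta>0$ and $r_j\to0$ with $|S\cap B(x_0,r_j)|\ge\delta r_j^{2n}$. Pass to a subsequence so that $u_{x_0,r_j}\to U$. By (7), applied at the radii $Rr_j$ for each fixed $R\ge1$, the function $U$ is convex. Its zero set $Z$ has measure at least $\delta$ by (5), and so has nonempty interior.

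By (5), every ball with closure in $\operatorname{int}Z$ satisfies the hypothesis of Lemma 4. Now let $U'$ be any blow-up, with zero set $Z'$. Lemma 4 shows that $Z'\supset\mathbb R_+Z$. It also bounds the density of $S$ from below, uniformly in all small balls centred on $S$ near $x_0$. So $U'$ is convex by (7). Proposition 6 and (5) now give Part 2.

Taking $U'=U$ shows that $Z$ is a cone. If $U'$ is another blow-up with fixed centre $x_0$, we may exchange the roles of $U$ and $U'$, so $Z'=Z$. Proposition 6 then gives $U'=U$. This proves Part 1.

**Part 3.** If $Z=\mathbb C^n$, then $x_0\in\operatorname{int}S$ by (5). Let $x_0\in\partial S$. Lemma 4 provides a fixed truncated open circular cone $W$ with $x+W\subset S$ for all $x\in S$ near $x_0$. It follows that $x-W$ misses $S$ near $x_0$ whenever $x\in\partial S$. So near $x_0$, $S$ is a Lipschitz epigraph in the direction of the axis of $W$.

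**Part 4.** Work in a fixed chart. At a corner $x$, the tangent cone lies in two half-spaces with linearly independent normals. So there are independent rational vectors $\nu_1,\nu_2$ and rational numbers $\varepsilon,r>0$ such that
$$\langle\nu_i,y-x\rangle\le\varepsilon|y-x|\qquad\text{for }y\in S\cap B(x,r),\ i=1,2 .$$
We can take $\varepsilon$ less than half the smaller singular value of the pair $(\nu_1,\nu_2)$.

Two corners $x,y$ with the same data and $|x-y|<r$ satisfy $|\langle\nu_i,y-x\rangle|\le\varepsilon|y-x|$. So the corners with given data lie locally on a Lipschitz graph over $\{\nu_1,\nu_2\}^\perp$. There are only countably many choices of data.

**Part 5.** Let $\Gamma\subset\mathbb R^n$ be a closed convex cone with interior. Let $\Sigma$ be the set of unit vectors $e$ with $e\cdot t\le0$ for all $t\in\Gamma$. Use logarithmic coordinates $z$ on $(\mathbb C^*)^n\subset\mathbb P^n$. Put $\xi=\operatorname{Re}z$ and $\alpha=\frac2{n+1}(1,\dots,1)$.

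Choose a smooth $g\ge0$ on $\mathbb R^n$ with zero set $\{0\}\cup\Sigma$, such that $g=2|\xi|^2$ near $0$ and
$$g=\log\Big(1+\sum e^{2\xi_j}\Big)-\alpha\cdot\xi\quad\text{for large }|\xi|.$$
The last expression is at least $c|\xi|$. Then $\phi=g(\xi)+\alpha\cdot\xi$ is a smooth metric on $\mathcal O(1)$, and the coordinates are normalized at $0$.

By torus invariance, the psh envelope is the convex envelope. So for $v\in\mathbb R^n$ and small $r>0$, the set $rv+i\mathbb R^n$ lies in $S$ exactly when
$$g(y)\ge4r\,v\cdot y-2r^2|v|^2\qquad\text{for all }y\in\mathbb R^n,$$
and otherwise misses $S$.

If $v\notin\Gamma$, this fails at a point of $\Sigma$ for small $r$. If $v\in\operatorname{int}\Gamma$, it holds near $y=0$ and on $\{v\cdot y\le0\}$. On the remaining set $g(y)\ge c|y|$, so it holds there too for small $r$. Thus $0$ is thick, and its tangent cone is $\Gamma+i\mathbb R^n$. ∎

## 6. Proof of Theorem B

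By Theorem A(2), the hypothesis implies
$$ku(x_k+z/\sqrt k)\to2\operatorname{dist}(\xi,\Gamma)^2\quad\text{locally uniformly},\qquad\xi=\operatorname{Re}z.\tag{12}$$
This is the only information about the droplet that the proof of kernel convergence uses. Put
$$w(\xi)=2|\xi|^2-2\operatorname{dist}(\xi,\Gamma)^2=\sup_{t\in\Gamma}\,(4t\cdot\xi-2|t|^2),\qquad\psi_\infty(z)=w(\xi)-\operatorname{Re}z^2 .$$

For a section $s$ of $L^k$ and a local weight $\Theta$, define
$$\hat s(z)=\Big(\frac{\mu'}{k^n}\Big)^{1/2}s\Big(x_k+\frac z{\sqrt k}\Big)e^{-\frac k2P_{x_k}(z/\sqrt k)},\qquad\hat\Theta(z)=\Theta\Big(x_k+\frac z{\sqrt k}\Big)-k\operatorname{Re}P_{x_k}\Big(\frac z{\sqrt k}\Big).$$
By (4) and (12), $\widehat{k\phi}\to|z|^2$ and $\widehat{k\check\phi}\to\psi_\infty$. The contribution of $\{|z|<R\}$ to $\|s\|^2$ is $(1+o(1))\int_{B_R}|\hat s|^2e^{-|z|^2}d\lambda$.

For an orthonormal basis $(s_j)$ of $V_k$, put $\hat K_k(z,z')=\sum_j\hat s_j(z)\overline{\hat s_j(z')}$. We must show $\hat K_k\to K_\Gamma$. These kernels are holomorphic in $(z,\bar z')$, and locally bounded by (3) and Cauchy–Schwarz. By Montel's theorem and polarization, it is enough to prove pointwise convergence of
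$$\hat K_k(z,z)=\max\{|\hat s(z)|^2:\ s\in V_k,\ \|s\|\le1\}.$$

Let $\mathcal F$ be the space of entire functions in $L^2(e^{-|z|^2}d\lambda)$. The Bargmann transform
$$\mathcal Bg(z)=\pi^{-n/2}(2/\pi)^{n/4}\,e^{-z^2/2}\int_{\mathbb R^n}e^{2t\cdot z-|t|^2}g(t)\,dt$$
is unitary from $L^2(\mathbb R^n)$ onto $\mathcal F$. Completing the square shows that $K_\Gamma$ is the reproducing kernel of $\mathcal F_\Gamma=\mathcal B(L^2(\Gamma))$.

### 6.1 Upper bound

Let $s_k\in V_k$ with $\|s_k\|\le1$. A subsequence of $\hat s_k$ converges locally uniformly to some $f=\mathcal Bg$ with $\|f\|_{\mathcal F}\le1$. By (3) and (12),
$$|f(z)e^{z^2/2}|^2\le Ce^{w(\xi)} .$$

Suppose $\Gamma\subset\{t\cdot\nu\le b\}$. Then $w(\sigma\nu)\le4\sigma b$ for $\sigma>0$. So the Fourier transform of $e^{2\sigma(t\cdot\nu-b)-|t|^2}g(t)$ is bounded, uniformly in $\sigma>0$.

Let $\chi\in C_c^\infty(\{t\cdot\nu>b\})$. As $\sigma\to\infty$, the Fourier transform of $e^{-2\sigma(t\cdot\nu-b)}\chi$ tends to zero in $L^1$. Parseval's identity gives $\int\chi\,e^{-|t|^2}g\,dt=0$.

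Hence $g$ is supported in $\Gamma$, so $f\in\mathcal F_\Gamma$. This proves $\limsup\hat K_k(z,z)\le K_\Gamma(z,z)$.

### 6.2 Lower bound

Let $0\ne g\in C_c^\infty(\operatorname{int}\Gamma)$, and put $f=\mathcal Bg$ and $F=e^{z^2/2}f$. We construct sections approximating $f$. The envelope has degenerate curvature outside the droplet, so we first graft a strictly psh weight onto it.

*A local weight.* Integration by parts gives $|F(z)|^2\le C_N(1+|z|)^{-N}e^{w(\xi)}$ for every $N$. Define
$$\Psi(z)=\log\Big(|F(z)|^2+\int_{\eta\in\mathbb R^n,\,|\eta|\le1}|F(z+i\eta)|^2d\eta\Big)-\operatorname{Re}z^2+(n+2)\log(1+|z|^2).$$
The integral is positive, because $F$ cannot vanish on an open piece of $z+i\mathbb R^n$. So $\Psi$ is smooth, and
$$dd^c\Psi\ge\frac{dd^c|z|^2}{(1+|z|^2)^2},\qquad|f|^2e^{-\Psi}\le(1+|z|^2)^{-n-2},\qquad\lim_{z\to\infty}(\Psi-\psi_\infty)=-\infty.\tag{13}$$
In particular $\Psi\le|z|^2+C_2$ for some $C_2\ge0$.

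*A global weight.* Since $x_0\notin\mathbb B_+(L-D)$, the class $L-D$ has a singular metric with strictly positive curvature current that is smooth near $x_0$. So for a fixed large $k_1\ge k_0$, there is a metric $\psi_1$ on $k_1L-K_X$, smooth near $x_0$, such that $\psi_1-\sum(k_1t_i+1)\log|\sigma_i|^2$ is strictly psh. Put
$$\Theta_k=(k-k_1)\check\phi+\psi_1 .$$
This is a psh metric on $kL-K_X$. After adding a constant to $\psi_1$, we have $\hat\Theta_k\to\psi_\infty$ locally uniformly.

*Gluing.* Fix $R\ge1$. Choose $b\ge0$ so that $\Psi>\psi_\infty-b+1$ on $\overline B_{3R}$. By (13), choose $R'>3R$ so that $\Psi<\psi_\infty-b-1$ on $\partial B_{R'}$. Define $\Psi_k=\Theta_k-b$ outside $x_k+k^{-1/2}B_{R'}$, and by
$$\hat\Psi_k=\max(\hat\Theta_k-b,\Psi)$$
inside. For large $k$ this is a psh metric on $kL-K_X$, and
$$\hat\Psi_k=\Psi\ \text{ on }B_{3R},\qquad\Psi_k\le(k-k_1)\phi+\psi_1+C_2+1\ \text{ on }X_1.\tag{14}$$
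The constant in (14) does not depend on $R$.

*Solving $\bar\partial$.* Let $0\le\chi_R\le1$ be supported in $B_{2R}$, equal to $1$ on $B_R$, with $|d\chi_R|\le C/R$. Let $a_k$ be the smooth section of $L^k$ with $\hat a_k=\chi_Rf$, extended by zero. Regard it as an $(n,0)$-form with values in $kL-K_X$.

Apply Hörmander's theorem in the coordinate $z$. By (13), it gives $v_k$ with $\bar\partial v_k=\bar\partial a_k$ and
$$\int_X|v_k|^2e^{-\Psi_k}\le CR^4\int_{B_{2R}\setminus B_R}R^{-2}|f|^2e^{-\Psi}d\lambda\le CR^{-2}.$$
The measure $e^{-k_1q}\mu$ has bounded density, and $\psi_1$ is locally bounded above. Together with (14), this gives $\|v_k\|\le C/R$ for large $k$, with $C$ independent of $R$.

The section $s_k=a_k-v_k$ is holomorphic. Near $D_i$ it equals $-v_k$, so $|s_k|^2|\sigma_i|^{-2(kt_i+1)}$ is locally integrable. Hence $s_k\in V_k$. Also
$$\limsup_k\|s_k\|\le\|f\|_{\mathcal F}+C/R.$$
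Fix $z$ and take $R>|z|+1$. Since $\hat v_k$ is holomorphic on $B_R$, we get $|\hat s_k(z)-f(z)|\le C_z/R$. Letting $k\to\infty$ and then $R\to\infty$ yields
$$\liminf_k\hat K_k(z,z)\ge|f(z)|^2/\|f\|_{\mathcal F}^2 .$$
Such $f$ are dense in $\mathcal F_\Gamma$, so $\liminf\hat K_k(z,z)\ge K_\Gamma(z,z)$. This proves convergence of the kernels.

### 6.3 The remaining assertions

For $x_k=x_0$, the hypothesis of the theorem is Theorem A(1).

Suppose $x_0$ is regular and $x_k\in\partial S$. Any limit $Z'$ in Theorem A(2) is convex, contains the half-space $Z$, and does not have $0$ in its interior. So $Z'=Z$. Taking $\Gamma=\{t_1\le0\}$ gives (1).

To prove (2), it suffices to consider sequences $y_k\to x_0\in\Omega\setminus T$, and we may pass to subsequences. If $x_0\notin S$, both sides tend to zero, the left side by (3). Otherwise $x_0$ is thick. Let $x_k$ be a point of $S$ nearest to $y_k$ in normalized coordinates, and put $r_k=|y_k-x_k|$.

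*Case 1: $\sqrt k\,r_k$ is bounded.* We may assume that $\sqrt k(y_k-x_k)\to z$ and that $\sqrt k(S-x_k)$ converges to a model set $Z'$. Both sides of (2) then tend to
$$(2/\pi)^n\int_{Z'}e^{-2|\zeta-z|^2}d\lambda(\zeta),$$
the left by the kernel limit and the right by dominated convergence.

*Case 2: $\sqrt k\,r_k\to\infty$.* The right side tends to zero. Apply Theorem A(2) at scale $r_k$, with $(y_k-x_k)/r_k\to e$. The limit set contains $0$, and its interior misses $B(e,1)$. So its distance from $e$ is $1$, and $u(y_k)\sim2r_k^2$. The left side tends to zero by (3). ∎

## 7. Proof of Theorem C

**Part 1.** Write $u_t,S_t,T_t$ for the objects attached to $D=tE$, and put $S_t=X$ for $t\le0$. The sets $S_t$ decrease with $t$, and lie in $\Omega=X\setminus E$ for $0<t<t_*$. By Theorems A(4) and B, it suffices to show that $\mathcal H^{2n-1}(T_t)=0$ for almost every $t$.

Let $x\in S_t$. Choose a cutoff $\chi$ equal to $1$ near $x$ and supported in a chart in $\Omega$. For $x'$ near $x$, put $h=|x-x'|$ and $\kappa(z)=z+\chi(z)(x-x')$. Since $u_t$ is $C^{1,1}$ in the chart and $dd^cu_t\le dd^c\phi$, we have
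$$dd^c(u_t\circ\kappa)\le(1+Ch)\,dd^c\phi .$$
So $\phi-(1+Ch)^{-1}u_t\circ\kappa$ competes for the envelope with parameter $t/(1+Ch)$. It equals $\phi$ at $x'$. Hence there is an integer $N=N(x,t)$ such that
$$x'\in S_{t-N|x-x'|}\qquad\text{whenever }|x-x'|<1/N.\tag{15}$$

Fix $N$ and a coordinate ball $B$ of diameter less than $1/N$. Let $\mathcal P$ be the set of pairs $(x,t)$ with $x\in T_t\cap B$ that satisfy (15). If $\mathcal P$ is nonempty, define on $B$ the Lipschitz function
$$H(x')=\sup_{(x,t)\in\mathcal P}\big(t-N|x-x'|\big).$$
By (15), $\{H>t\}\subset S_t$ for every $t$.

Let $(x,t)\in\mathcal P$. Then $H(x)\ge t$, and $\{H>t\}$ has density zero at $x$. So $H(x)=t$, and $H$ cannot have a nonzero derivative at $x$. By the coarea formula, the set where $H$ has no nonzero derivative meets almost every level set in an $\mathcal H^{2n-1}$-null set. Countably many pairs $(N,B)$ account for all thin points, which proves Part 1.

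**Part 2.** For rational $D$, regularity of $\phi$ beyond $C^2$ was used only in Lemma 4. Here that lemma is not needed. By hypothesis, the density of $S$ in $B(x_0,r)$ is bounded below for all small $r$. So by (7), every blow-up with centre $x_0$ is convex. By (5), its zero set is the given half-space. Proposition 6 then gives (12) with $x_k=x_0$, and Sections 6.1 and 6.2 give (1). ∎
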